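# The persistent homology of area in every dimension and codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the volume of mod 2 chains with a prescribed, possibly empty, boundary in a closed Riemannian manifold has a persistence diagram. This holds in every dimension and codimension and for every metric. The endpoints of the bars are volumes of stationary integral varifolds. For $k$-chains in an $n$-manifold, a finite bar of degree $d$ born at level $b$ has length at most $C(d+1)\,b^{-k/(n-k)}$. We deduce Morse inequalities on the entire space of chains and a quantitative mountain pass theorem.

## 1. Introduction

Morse designed his functional topology [Mor40] for lower semicontinuous functionals with compact sublevel sets. Its best known application is the theorem of Morse and Tompkins [MT39], also found by Shiffman [Shi39], that a curve spanning two minimal discs of minimum type spans a third one. Bauer, Medina-Mardones and Schmahl [BMS] rebuilt this theory on persistent homology. Their account rests on *q-tameness*: the maps between the homology groups of distinct sublevel sets have finite rank. This property gives a persistence diagram, and the diagram gives Morse inequalities. They establish it for the Douglas functional, which sees only discs.

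For submanifolds of arbitrary dimension and topology, the natural functional is the mass of a flat chain. It too is lower semicontinuous with compact sublevel sets. Almgren began its Morse theory by computing the homotopy groups of the space of cycles [Alm62], and he and Pitts [Pit81] obtained stationary integral varifolds by min-max.

Most later work concerns classes that survive in the whole space, that is, infinite bars. Gromov [Gro03] and Guth [Gut09] estimated the levels at which these appear. The Weyl law for cup powers of the fundamental class was proved in [LMN18], [GL22], [Sta24] and, in the remaining dimensions, in [W26].

Much less is known about the rest of the topology of the sublevel sets. Marques, Montezuma and Neves [MMN23] proved Morse inequalities for hypersurfaces, for generic data in ambient dimensions three to seven. Their proof relies on regularity and multiplicity one theorems that have no counterpart in higher codimension. We show that a Morse theory in the sense of [Mor40, BMS] exists without them.

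Let $M$ be a closed connected Riemannian $n$-manifold and let $1\le k<n$. Let $\Gamma\subset M$ be a closed smooth $(k-1)$-dimensional submanifold that is null-homologous mod 2. We allow $\Gamma=\emptyset$. Let $\mathcal X$ be the space of mod 2 flat $k$-chains of finite mass with boundary $\Gamma$, with the flat topology. Let $\mathcal X_t$ be the set of those of mass at most $t$. A *critical varifold* is an integral $k$-varifold $W$ that is stationary in $M\setminus\Gamma$ and satisfies $\|W\|\ge\|T\|$ for some $T\in\mathcal X$.

**Theorem.** *There is a constant $C=C(M,\Gamma,k)$ such that the following hold for every $d\ge0$ and every field of coefficients.*

1. *The persistent Čech homology $\check H_d(\mathcal X_\bullet)$ is q-tame, so it has a persistence diagram.*
2. *Every finite bar $(b,e)$ of this diagram satisfies*
$$e-b\le C\min\Big\{(d+1)\,b^{-\frac{k}{n-k}},\ (d+1)^{\frac{n-k}{n}}\Big\},$$
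*and every infinite bar is born at a level $b\le C(d+1)^{\frac{n-k}{n}}$.*
3. *Every finite endpoint of a bar is the mass of a critical varifold.*

The estimate for finite bars says that at high levels mass has only shallow critical points, whatever the metric. Consequently each degree has only finitely many bars longer than a given $\epsilon$, although the functional is unbounded. Morse inequalities therefore hold on all of $\mathcal X$ (Corollary 5.2).

In degree zero we obtain a mountain pass theorem (Corollary 6.4). A strict local minimizer of mass $b$ that is not the unique minimizer in its homology class forces a critical varifold with mass in
$$\big(b,\ b+C(1+b)^{-k/(n-k)}\big].$$
For hypersurfaces with boundary, mountain pass theorems without such a bound are in [DR18, Mon20]. The estimate is in the spirit of the catenoid estimate [KMN20].

The main tool is Theorem 3.1, which spreads out the mass of a $P$-parameter family at scale $\rho$ while raising mass by at most $CP\rho^k$. It combines the mod 2 cancellation of [Gut09] with the covering trick of Kolmogorov and Ostrand [Ost65], applied at all scales below $\rho$. A deformation whose output has mass bounded independently of its input also appears in [W26].

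Theorem 3.1 also removes the main obstacle to q-tameness. The approximation theorems of [LMN18, GL22, Sta24] control mass up to a small error only for families whose mass does not concentrate, and a sublevel set has no such property. In codimension one, that hypothesis was removed by Zhou [Zho17].

### Summary

We develop functional topology for mass in all dimensions and codimensions. The new results are the existence of the diagram and the bound on its finite bars. The exponent for infinite bars is that of Gromov and Guth, who showed it to be optimal. Part 3 adapts the method of Pitts. We do not treat integer chains, the regularity or Morse index of the critical varifolds (see [GT26] for the latter), or the optimality of the exponent for finite bars.

### Outline

Section 2 fixes notation and recalls known results. Section 3 proves the deformation theorem. Parts 1, 2 and 3 of the main theorem are proved in Sections 4, 5 and 6, respectively.

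## 2. Flat chains and persistence theory

All chains are mod 2 flat chains of finite mass [Fle66], [Fed69, 4.2.26]. Such chains are rectifiable. We write $\mathbf M(T)$ for the mass of $T$, $\|T\|$ for its mass measure and $|T|$ for its varifold. The flat norm is
$$\mathcal F(T)=\inf\{\mathbf M(R)+\mathbf M(A): T=R+\partial A\}.$$
The sets $\mathcal X_t$ are compact. The group $\mathcal Z$ of $k$-cycles is complete in the mass metric. We use slicing and the deformation theorem freely. We also use that $T_i\to T$ and $\mathbf M(T_i)\to\mathbf M(T)$ imply $|T_i|\to|T|$ [Pit81, 2.1(18)].

The letter $C$ denotes constants depending only on $M$, $\Gamma$ and $k$. By triangulating $(M,\Gamma)$ we find $T_*\in\mathcal X$ that gives mass at most $Cr^k$ to every ball of radius $r$. Then $\mathcal X=T_*+\mathcal Z$. Fix $r_0\le1$ such that normal coordinates are 2-bi-Lipschitz on balls of radius $2r_0$. For an open ball $B$, we write $2B$ for the concentric ball of twice the radius.

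A *family* is a map from a compact polyhedron $X$ to $\mathcal X$ or $\mathcal Z$ that is continuous **in the mass metric**. Paths and homotopies are families too, unless stated otherwise. Mass measures have no atoms, so by compactness every family $F$ satisfies
$$\lim_{r\to0}\ \sup_{x\in X,\ y\in M}\|F(x)\|(B(y,r))=0.\tag{2.1}$$

We need the Almgren extension, in the form given in [LMN18, Theorem 2.11]. The standing homological assumption of that paper serves to define its widths and plays no role in this result.

**Theorem 2.1 (Almgren).** *For each $m$ there are $C_0,\delta_0>0$ with the following property. Let $Y$ be a subcomplex of the grid of mesh $3^{-l}$ on $[0,1]^m$. Let $\phi$ assign cycles to its vertices, with $\mathbf M(\phi(v)-\phi(w))\le f<\delta_0$ for adjacent vertices. Then $\phi$ extends to a family $Y\to\mathcal Z$ whose oscillation in mass on each cell is at most $C_0f$. The extension on a cell depends only on the values at the vertices of that cell.*

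Fix a degree $d$ and a field. We compare two persistence modules:

- $\check V_t=\check H_d(\mathcal X_t)$;
- $V_t$, the singular homology in degree $d$ of $\mathcal X_t$ with the mass metric.

The colimit $V_\infty$ is the homology of $\mathcal X$ with the mass metric. Let $\mathrm{Rips}_\delta(\mathcal X_t)$ be the complex whose simplices are the finite subsets of flat diameter less than $\delta$. Then $\check V_t=\lim_{\delta\to0}H_d(\mathrm{Rips}_\delta(\mathcal X_t))$; see [BMS, Appendix A]. There is a natural map $\iota_t\colon V_t\to\check V_t$, which subdivides a singular cycle into simplices of flat diameter less than $\delta$ and records their vertices.

A q-tame module has a persistence diagram, given by the barcode of its radical. A morphism whose kernel and cokernel have zero structure maps preserves the diagram [CCS16]. We call the points $(b,e)$ of the diagram *bars*. Taking a generator of the corresponding summand of the radical gives the following fact.

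> **(∗)** If $(b,e)$ is a bar of $V$ and $b<s<e$, then $V_s$ contains a class that vanishes at all levels above $e$, and whose image at any level in $(s,e)$ does not come from a level below $b$. In particular, this image is nonzero.

## 3. Thinning families of chains

This section is devoted to the following result.

**Theorem 3.1.** *Let $F\colon X\to\mathcal X$ be a family with $\dim X\le P$, where $P\ge1$, and let $0<\rho\le r_0$. There is a homotopy $F_s$, $0\le s\le1$, starting at $F$, such that for all $x$ and $s$:*

(a) $\mathbf M(F_s(x))\le\mathbf M(F(x))+CP\rho^k$;

(b) $\mathcal F(F_s(x)-F(x))\le C\rho\,(\mathbf M(F(x))+P\rho^k)$;

(c) *$\|F_1(x)\|(B)\le Cr^n\rho^{k-n}+CP\rho^k$ for every ball $B$ of radius $r\ge\rho$.*

*In particular, $\mathbf M(F_1(x))\le C\rho^{k-n}+CP\rho^k$.*

We shall improve the chains in many disjoint balls at once. General position ensures that, at each parameter, at most $P$ of these improvements fail. We begin with three lemmas.

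### 3.1. Local modifications

**Lemma 3.2.** *A cycle $D$ supported in a closed ball $K$ of radius less than $2r_0$ is joined to $0$ by a path of cycles supported in $K$ and of mass at most $C\,\mathbf M(D)$.*

*Proof.* We may assume that $K$ is Euclidean and $D\neq0$. We claim that, for every $\eta>0$, there is a finite sequence of cycles in $K$ from $0$ to $D$ whose masses are at most $3\mathbf M(D)$ and whose consecutive differences have mass at most $\eta$.

Let $D^t$ be the image of $D$ under dilation by $t\in[0,1]$ about the centre of $K$. Since $\mathbf M(D^t)=t^k\mathbf M(D)$ and $\|D\|$ has no atoms, there is $h>0$ such that $\|D^t\|(Q)\le\eta/3$ for all $t$ and all cubes $Q$ of side $h$.

The homotopy formula gives $D^{t'}-D^t=\partial A$, with $A$ supported in $K$ and $\mathbf M(A)\le C|t'-t|\,\mathbf M(D)$. For a suitable translate of the grid of mesh $h$, slicing gives
$$\partial(A\llcorner Q)=(D^{t'}-D^t)\llcorner Q+S_Q,\qquad \sum_Q\mathbf M(S_Q)\le C\,\mathbf M(A)/h.$$
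If $|t'-t|$ is small enough, the last sum is at most $\min\{\eta/3,\mathbf M(D)\}$. Adding the cycles $\partial(A\llcorner Q)$ one at a time then leads from $D^t$ to $D^{t'}$ within the required bounds. This proves the claim.

Apply the claim to $D$ with step size $\eta_1$, then to each consecutive difference with step size $\eta_2$, and so on, where $\eta_i=2^{-i}\mathbf M(D)$. This defines a map on the points of a nested sequence of partitions of $[0,1]$, whose mesh we may take to tend to zero. Its oscillation on an interval of the $i$-th partition is at most $C\eta_i$. By completeness it extends to the desired path. ∎

**Lemma 3.3.** *Let $T\in\mathcal X$, let $B$ be a ball of radius $r\le r_0$, and let $0<\theta<1$. There are a concentric closed ball $K$ with $B\subset K\subset2B$ and a cycle $D$ supported in $K$ such that*
$$\|T+D\|(K)\le\min\Big\{\|T\|(K),\ C\theta\,\|T\|(2B)+C\theta^{k-n}r^k\Big\}.$$
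*In particular, $\mathbf M(D)\le2\|T\|(2B)$.*

*Proof.* Work in normal coordinates and put $Z=T-T_*$. Choose $K$ so that $S=\partial(Z\llcorner K)$ has mass at most $C\|Z\|(2B)/r$. The deformation theorem with mesh $\theta r$ gives
$$Z\llcorner K=\Pi+Q+\partial A,$$
where $\mathbf M(Q)\le C\theta r\,\mathbf M(S)$ and $\Pi$ is a sum of $k$-faces of the grid within distance $Cr$ of $K$. There are at most $C\theta^{-n}$ such faces and the coefficients are mod 2, so $\mathbf M(\Pi)\le C\theta^{k-n}r^k$.

Let $\pi$ be the nearest point projection onto $K$. Then $D=\pi_\#(\Pi+Q)-Z\llcorner K$ is a cycle, and
$$(T+D)\llcorner K=T_*\llcorner K+\pi_\#(\Pi+Q).$$
This gives the second bound. If the first bound fails, take $D=0$ instead. ∎

**Lemma 3.4.** *Let $\dim X\le P$, $N\in\mathbb N$ and $\delta>0$. There are continuous functions $t_1,\dots,t_N\colon X\times[0,1]\to[0,1]$ with $t_i(x,0)=0$, and possibly discontinuous maps $x\mapsto x_i$ moving points of $X$ by less than $\delta$, with the following properties.*

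1. *For each $x$, at most $P$ of the numbers $t_i(x,1)$ differ from $1$. For each $(x,s)$, at most $P+1$ of the numbers $t_i(x,s)$ lie in $(0,1)$.*
2. *Let $\gamma_{i,y}$, for $1\le i\le N$ and $y\in X$, be paths in $\mathcal Z$ starting at $0$, with arbitrary dependence on $y$. Then $\sum_i\gamma_{i,x_i}(t_i(x,s))$ is a family over $X\times[0,1]$.*

*Proof.* Realize $X$ as a union of simplices in a Euclidean space. Let $G_1,\dots,G_N$ be translates of the union of the hyperplanes of a cubical grid whose cubes have diameter less than $\delta$. The image of a simplex of $X$ under any $P+1$ coordinate functions is a null set. Hence, for almost all translates, no point of $X$ lies on $P+1$ of the $G_i$. By compactness there is $h>0$ such that each $x$ is within distance $h$ of at most $P$ of them. Put
$$t_i(x,s)=\min\{1,\operatorname{dist}(x,G_i)/h\}\cdot\min\{1,\max\{0,Ns-i+1\}\}.$$
This gives property 1.

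In each open cube of the $i$-th grid that meets $X$, choose one point of $X$. Let $x_i$ be the point chosen in the cube containing $x$, and let $x_i=x$ on $G_i$. Off $G_i$ the path $\gamma_{i,x_i}$ is locally independent of $x$ and ranges over a finite set, and $t_i$ vanishes on $G_i$. This gives property 2. ∎

We call the addition of the sum in property 2 to a family a *round*. The index $i$ *fails at $x$* if $t_i(x,1)\ne1$.

For $r\le r_0$, cover $M$ by balls $B_1,\dots,B_N$ of radius $r$ with $r$-separated centres. Divide them into at most $C$ colours, so that the doubles of balls of the same colour are disjoint. A *sweep at scale $r$* consists of one round for each colour, in succession. In a sweep, the path $\gamma_{i,x_i}$ is supported in a closed ball $K_i$ with $B_i\subset K_i\subset2B_i$, which may depend on $x_i$. In each round we take $\delta$ so small that the current family varies by at most $\eta$ in mass between $x$ and $x_i$. The number $\eta>0$ is at our disposal.

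We will use the following observation twice. Fix $x$ and a set $J$ of indices, and let $\Omega=\bigcup_{i\in J}2B_i$. Assign each point outside $\Omega$ to the last $K_i$ that contains it. This gives a partition
$$M\setminus\Omega=\bigsqcup_{i\notin J}Q_i,\qquad Q_i\subset K_i,\tag{3.1}$$
such that the chain does not change on $Q_i$ after the round containing $i$.

### 3.2. Passing through the scales

Call a chain $T$ *$(r,a,E)$-thin* if there is a Borel set $\Omega$ with $\|T\|(\Omega)\le E$ such that $\|T\|(B\setminus\Omega)\le a$ for all balls $B$ of radius $r$. Put $\beta=1/(n-k+1)$.

**Lemma 3.5.** *There is $C_1=C_1(M,\Gamma,k)$ with the following property. Let $r\le r_0$ and $\tau>r^k$, and let $F$ be a family with $\dim X\le P$, $P\ge1$. Then there is a homotopy $F_s$ starting at $F$ with*
$$\mathbf M(F_s(x))\le\mathbf M(F(x))+C_1P\tau,\qquad \mathcal F(F_s(x)-F(x))\le C_1r\,(\mathbf M(F(x))+P\tau).$$
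*Moreover, if $F(x)$ is $(r,a,E)$-thin and $C_1a\le\tau$, then $F_1(x)$ is $(2r,a',E')$-thin, where*
$$a'=C_1\tau\,(r^k/\tau)^\beta,\qquad E'=(1+C_1a/\tau)E+C_1P\tau .$$

*Proof.* Perform a sweep at scale $r$ with $2N\eta\le r^k$, choosing the paths as follows. Let $T$ be the value at $x_i$ of the family at the beginning of the round.

- If $\|T\|(2B_i)>\tau$, we *skip* $i$: we use the constant path and $K_i=\overline{B_i}$.
- Otherwise, take $K_i$ and $D$ from Lemma 3.3 with $\theta=(r^k/\tau)^\beta$, and use the path from $0$ to $D$ given by Lemma 3.2.

A completed path raises the mass in $2B_i$ by at most $2\eta$. An incomplete one raises it by at most $C\tau$, and at any time at most $P+1$ paths are incomplete. Given a Borel set $U$, enlarge it by those balls $2B_i$ of the current colour that meet it, and apply these bounds. Doing this for each colour shows that, at every time,
$$\|F_s(x)\|(U)\le\|F(x)\|(U^{Cr})+CP\tau,\tag{3.2}$$
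where $U^{h}$ is the $h$-neighbourhood of $U$. Taking $U=M$ gives the mass bound. The cycle added in $2B_i$ has mass at most $C\|T\|(2B_i)$ and bounds a cone of mass at most $Cr\|T\|(2B_i)$. Summing over $i$ gives the flat bound.

Now suppose that $F(x)$ is $(r,a,E)$-thin. If $U$ is a union of $m$ balls $2B_i$, then (3.2) yields
$$\|F_s(x)\|(U)\le E+Cma+CP\tau.\tag{3.3}$$
Suppose that $m$ indices of one colour are skipped at $x$. At the beginning of that round, their disjoint doubles each carry mass at least $\tau/2$. Hence $m\tau/2\le E+Cma+CP\tau$. If $C_1$ is large enough, the hypothesis $C_1a\le\tau$ gives $m\le C(E/\tau+P)$.

Let $J$ be the set of indices that are skipped or fail at $x$, and let $\Omega=\bigcup_{i\in J}2B_i$. We have shown that $|J|\le C(E/\tau+P)$. By (3.3),
$$\|F_1(x)\|(\Omega)\le(1+Ca/\tau)E+CP\tau.$$
For $i\notin J$, Lemma 3.3 and (3.1) give
$$\|F_1(x)\|(Q_i)\le C\theta\tau+C\theta^{k-n}r^k+\eta\le C\tau(r^k/\tau)^\beta .$$
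A ball of radius $2r$ meets at most $C$ of the sets $Q_i$, which finishes the proof. ∎

*Proof of Theorem 3.1.* Put $r_j=2^{-j}\rho$. By (2.1) there is $l$ such that every $F(x)$ is $(r_l,a_l,0)$-thin, where $a_l=\rho^k/C_1$. For a constant $\Lambda>1$ to be fixed, set
$$\tau_j=\Lambda\,2^{j/2}r_j^k+2^{j-l}\rho^k\qquad(0\le j\le l).$$
Then $C_1a_l\le\tau_l$ and $\tau_j\le2\tau_{j-1}$. Since $k\ge1$, we also have $\sum_j\tau_j\le C\Lambda\rho^k$.

Apply Lemma 3.5 with $(r_j,\tau_j)$ for $j=l,l-1,\dots,0$, and concatenate the homotopies. Put $a_{j-1}=C_1\tau_j(r_j^k/\tau_j)^\beta$. For $1\le j\le l$ we have
$$a_{j-1}/\tau_{j-1}\le2C_1\Lambda^{-\beta}2^{-j\beta/2}.$$
Fix $\Lambda$ so that $2C_1^2\Lambda^{-\beta}\le1$. Then the hypothesis $C_1a_j\le\tau_j$ holds at every step, and
$$\prod_{j=0}^l(1+C_1a_j/\tau_j)\le C$$
independently of $l$.

The final chains are therefore $(2\rho,C\rho^k,CP\rho^k)$-thin. A ball of radius $r\ge\rho$ is covered by $C(r/\rho)^n$ balls of radius $2\rho$, so (c) follows. Summing the first two estimates of Lemma 3.5 over $j$ gives (a) and (b). ∎

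## 4. Existence of persistence diagrams

We now prove part 1 of the main theorem, together with a comparison that lets us work with families from then on.

**Theorem 4.1.** *The modules $V$ and $\check V$ are q-tame and have the same persistence diagram.*

As in [BMS], the reason is a form of local connectivity of the filtration. Here it mixes the two metrics: spheres of small flat diameter can be filled continuously in mass.

### 4.1. Local connectivity

**Lemma 4.2.** *For each $j\ge0$ there are $m_j,c_j>0$ such that every family $D\colon S^j\to\mathcal Z$ of mass at most $m\le m_j$ is homotopic to $0$ through cycles of mass at most $c_jm$.*

*Proof.* Identify $S^j$ with $\partial[0,1]^{j+1}$. Apply Theorem 2.1 on $S^j\times[0,3^{-l}]$, assigning the values of $D$ to the bottom vertices and $0$ to the top vertices. We obtain a homotopy $H^1$, of mass at most $(2C_0+1)m$, from some family $D'$ to $0$. The extension on the bottom depends only on the bottom vertices. So for large $l$ we have $\mathbf M(D-D')\le m/2$ everywhere.

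Repeat with $D-D'$ to obtain $H^2$, and so on, parametrizing each homotopy by $[0,1]$. The series $\sum_iH^i$ converges uniformly in mass to the required homotopy. ∎

**Lemma 4.3.** *Let $F,G\colon X\to\mathcal X$ be families with $\dim X\le P$, $P\ge1$. Let $r\le r_0$ and $\tau>0$. Suppose that for all $x$,*
$$\mathcal F(F(x)-G(x))\le r\tau,\qquad \|F(x)-G(x)\|(B)\le\tau\ \text{ for all balls $B$ of radius }r.$$
*Then $F$ and $G$ are homotopic to families $F_1$ and $G_1$ with $\mathbf M(F_1(x)-G_1(x))\le CP\tau$. At each $x$, both homotopies raise mass by at most $CP\tau$ and move chains by at most $CP\tau$ in the flat norm.*

*Proof.* For a cycle $D$ define
$$\Phi(D)=\inf\{\mathbf M(R)+r^{-1}\mathbf M(A)\},\qquad \phi_i(D)=\inf\{\|R\|(2B_i)+r^{-1}\|A\|(2B_i)\},$$
with both infima over all decompositions $D=R+\partial A$. Then $\Phi$ is subadditive and $\mathcal F\le\Phi\le\min\{\mathbf M,\mathcal F/r\}$. Each $\phi_i$ is 1-Lipschitz in mass and satisfies $\phi_i(D)\le\|D\|(2B_i)$. The sum of the $\phi_i$ over one colour is at most $\Phi$.

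We perform a sweep at scale $r$ on both families, using the same functions $t_i$ and points $x_i$, with $N\eta\le\tau$. Let $T,T'$ be the current values of the two families at $x_i$. Put $D=T-T'$ and $\varphi_i=\phi_i(D)+\eta$. Choose a decomposition $D=R+\partial A$ of value at most $\varphi_i$. By slicing, choose $K_i$ so that
$$Z_i:=\partial(A\llcorner K_i)=D\llcorner K_i+R_i,\qquad \mathbf M(R_i)\le\varphi_i,$$
with $R_i$ supported in $K_i$. Note that $\Phi(Z_i)\le\varphi_i$ and $\mathbf M(Z_i)\le2\|D\|(2B_i)+\eta$.

Use the path from $0$ to $Z_i$ of Lemma 3.2 for the family whose value at $x_i$ has *more* mass in $K_i$, breaking ties arbitrarily. Use the constant path for the other family. Up to the error $R_i$, this replaces the heavier chain by the lighter one on $K_i$. So at $x$, a completed path raises mass by at most $\varphi_i+2\eta$, and leaves a difference of mass at most $\varphi_i+\eta$ in $K_i$.

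We follow two quantities through the sweep.

- Let $u$ be the supremum, over all parameters, of the mass of the difference in a ball of radius $2r$. Initially $u\le C\tau$. Every added cycle has mass at most $C(u+\eta)$, and there are at most $C$ rounds. Hence $u\le C\tau$ throughout, and each incomplete path has mass at most $C\tau$.
- Let $v$ be the value of $\Phi$ on the difference at $x$. Initially $v\le\tau$. In each round $\sum_i\varphi_i\le v+2N\eta$, so the round replaces $v$ by at most $2v+CP\tau$. Hence $v\le CP\tau$ throughout.

It follows that the sum of the $\varphi_i$ over all rounds is at most $CP\tau$. This proves the bounds on both homotopies.

Finally, apply (3.1) with $J$ the set of indices that fail at $x$, so that $|J|\le CP$. The final difference has mass at most $CP\tau$ on $\Omega$, by the bound on $u$. Outside $\Omega$ its mass is at most $\sum_i(\varphi_i+\eta)\le CP\tau$. ∎

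**Proposition 4.4.** *For all $q$, $L$ and $\epsilon>0$ there is $\delta>0$ with the following property. Let $Y$ be a simplicial complex of dimension at most $q$, and let $Y'$ be a subcomplex containing all vertices. Let $f\colon Y'\to\mathcal X_L$ be continuous in mass, and suppose that $f(\sigma\cap Y')$ has flat diameter less than $\delta$ for every simplex $\sigma$ of $Y$. Then $f$ extends to $Y$, continuously in mass, so that for every $\sigma$*
$$\operatorname{diam}_{\mathcal F}f(\sigma)<\epsilon,\qquad \sup_\sigma\mathbf M\circ f\le\sup_{\sigma\cap Y'}\mathbf M\circ f+\epsilon.$$

*Proof.* We extend over one skeleton at a time, choosing the tolerances backwards from dimension $q$. It therefore suffices to treat the case where $Y$ is a $(j+1)$-simplex and $Y'=S^j$ is its boundary. Put $P=j+1$, and let $G$ be a constant family equal to one of the values of $f$.

Let $\tau\in(0,1)$ be small, and let $r=C_2(L+1)\rho/\tau$ with $C_2$ a large constant. Take $\delta=\rho$, where $\rho$ is small depending on $\tau$, $L$ and $j$. Apply Theorem 3.1 at scale $\rho$ to $f$ and to $G$.

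By (b), the resulting families are at flat distance at most $C\rho(L+1)\le r\tau$. By (c), they give mass at most $C((r/\rho)^n+P)\rho^k$ to balls of radius $r$. The ratio $r/\rho$ does not depend on $\rho$, so this is at most $\tau/2$ when $\rho$ is small.

Lemma 4.3 now deforms the two families until their difference has mass at most $CP\tau$. Lemma 4.2, applied to this difference, joins them to each other. Altogether $f$ is homotopic to the constant family $G$. The homotopy has mass at most $\sup\mathbf M\circ f+c\tau$ and stays within flat distance $c\tau$ of $G$, where $c$ depends only on $j$, $M$, $\Gamma$ and $k$. Taking $\tau<\epsilon/(2c)$ gives the extension. ∎

### 4.2. Proof of q-tameness

*Proof of Theorem 4.1.* Fix $s<t$ and put $s'=(s+t)/2$. We construct a map $\psi\colon\check V_s\to V_t$ of finite rank such that $\psi\iota_s$ and $\iota_t\psi$ are the structure maps of $V$ and $\check V$. Then both modules are q-tame, and the kernel and cokernel of $\iota$ have zero structure maps, which proves the theorem.

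Let $\delta_1$ be given by Proposition 4.4 for $q=d+1$, $L=s'$ and $\epsilon=t-s'$. Call a mass-continuous map on a simplicial complex *fine* if it takes values in $\mathcal X_{s'}$ and the image of each simplex has flat diameter less than $\delta_1/2$. Two fine maps on a complex $Y$ of dimension at most $d$ that agree on vertices are homotopic in $\mathcal X_t$. This follows from Proposition 4.4 applied to $Y\times[0,1]$, triangulated without new vertices.

For small $\delta$, Proposition 4.4 also gives a fine map $\alpha$ on the $(d+1)$-skeleton of $\mathrm{Rips}_\delta(\mathcal X_s)$ that sends each vertex to itself. Define $\psi$ as the composite
$$\check V_s\longrightarrow H_d(\mathrm{Rips}_\delta(\mathcal X_s))\xrightarrow{\ \alpha_*\ }V_t .$$
Since $\mathcal X_s$ is compact, the inclusion $\mathrm{Rips}_{\delta/3}(\mathcal X_s)\subset\mathrm{Rips}_\delta(\mathcal X_s)$ is contiguous to a map into the finite subcomplex spanned by a finite net. Hence $\psi$ has finite rank.

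Represent a class in $V_s$ by a family $F\colon Y\to\mathcal X_s$ and a cycle on a $d$-dimensional complex $Y$. After subdivision, $F$ is fine and its values on vertices define a simplicial map $g\colon Y\to\mathrm{Rips}_\delta(\mathcal X_s)$. The maps $F$ and $\alpha g$ are fine and agree on vertices, so they are homotopic in $\mathcal X_t$. Thus $\psi\iota_s$ is the structure map.

For the other composite, let $\kappa>0$. For sufficiently small $\delta'<\delta$, there is a fine map $\alpha'$ on the $d$-skeleton of $\mathrm{Rips}_{\delta'}(\mathcal X_s)$ that fixes vertices and sends simplices to sets of flat diameter less than $\kappa$. Let the cycle $z$ represent the $\delta'$-component of a class $\xi\in\check V_s$. Then $\psi\xi=\alpha_*z=\alpha'_*z$ in $V_t$. By the definition of $\iota_t$, the $\kappa$-component of $\iota_t\alpha'_*z$ is the class of $z$ in $\mathrm{Rips}_\kappa(\mathcal X_t)$. As $\kappa$ is arbitrary, $\iota_t\psi$ is the structure map. ∎

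## 5. Generalized Morse inequalities

Having a diagram, we use Theorem 3.1 to locate its points.

**Theorem 5.1.** *Let $0<\rho\le r_0$, and put $\ell=C\rho^{k-n}$ and $h=C(d+1)\rho^k$ for a suitable constant $C$. Then:*

1. *the map $V_{\ell+h}\to V_\infty$ is surjective;*
2. *a class in $V_s$ that vanishes in $V_\infty$ already vanishes in $V_{\max\{s,\ell\}+h}$.*

*Consequently, part 2 of the main theorem holds.*

*Proof.* For the first claim, represent a class by a family on a $d$-dimensional complex and apply Theorem 3.1 with $P=d+1$.

For the second, there is a family $F\colon X\to\mathcal X$ with $\dim X\le d+1$ and a subcomplex $Y$ with $F(Y)\subset\mathcal X_s$, such that the class is the image of a cycle in $Y$ that bounds in $X$. Apply Theorem 3.1 to $F$. By (a), the homotopy keeps $Y$ in $\mathcal X_{s+h}$. By (c), it ends with all of $X$ in $\mathcal X_{\ell+h}$. So the class vanishes at the stated level.

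By (∗), infinite bars therefore satisfy $b\le\ell+h$, and finite bars satisfy
$$e\le\max\{b,\ell\}+h.$$
The choice $\rho=r_0(d+1)^{-1/n}$ gives both bounds of order $(d+1)^{(n-k)/n}$. If $b\ge Cr_0^{k-n}$, we may choose $\rho$ so that $\ell=b$, which gives
$$e-b\le C(d+1)\,b^{-k/(n-k)}.$$
For smaller $b$, this estimate follows from the previous one after enlarging $C$. ∎

Following [BMS, Section 3], the *cap number* $c_d^\epsilon$ is the number of bars of degree $d$ longer than $\epsilon$, plus the number of finite bars of degree $d-1$ longer than $\epsilon$. The *essential dimension* $p_d$ is the number of infinite bars of degree $d$, so that $p_d=\dim V_\infty$.

**Corollary 5.2.** *For every $\epsilon>0$ and $d\ge0$, the numbers $c^\epsilon_d$ and $p_d$ are finite, and*
$$\sum_{j=0}^d(-1)^{d-j}\,(c_j^\epsilon-p_j)\ \ge\ 0 .$$

*Proof.* By Theorem 5.1, the bars of degree $d$ longer than $\epsilon$ are born in a bounded subset of $[0,\infty)$. Each of them therefore contains, in its interior, one of finitely many fixed closed intervals of length $\epsilon/3$. By q-tameness, only finitely many bars contain a given such interval. The inequalities now follow from [BMS, Theorem 3.3]: the sum equals the number of finite bars of degree $d$ longer than $\epsilon$. ∎

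The numbers $p_d$ are explicit. By Almgren's isomorphism [Alm62], in its version for the mass metric [Pit81, 4.6], they are the Betti numbers of the product of Eilenberg–MacLane spaces $\prod_{j\ge0}K(H_{k+j}(M;\mathbb Z_2),j)$.

## 6. Persistent homology and minimal submanifolds

It remains to show that the events counted by the cap numbers are caused by solutions of the variational problem.

**Theorem 6.1.** *Every finite endpoint of a bar is the mass of a critical varifold.*

### 6.1. Critical values

Let $\mathbf F$ denote the varifold metric of [Pit81]. An *$(\epsilon,\delta)$-descent* of $T\in\mathcal X$ in an open set $U$ is a sequence $T=T_0,\dots,T_m$ in $\mathcal X$, with each $T_i-T$ supported in $U$, such that
$$\mathbf M(T_i-T_{i-1})\le\delta,\qquad \mathbf M(T_i)\le\mathbf M(T)+\delta,\qquad \mathbf M(T_m)<\mathbf M(T)-\epsilon.$$
We use Pitts's theorem that stationary almost minimizing varifolds are integral. It is a local result, valid in every codimension, and we state its contrapositive.

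**Theorem 6.2 (Pitts [Pit81, Theorems 3.9 and 3.13]).** *Let $W$ be a $k$-varifold that is stationary but not integral in an open set $U\subset M\setminus\Gamma$. Then there is $\epsilon>0$ such that every $T\in\mathcal X$ with $\mathbf F(|T|,W)<\epsilon$ has an $(\epsilon,\delta)$-descent in $U$ for every $\delta>0$.*

The proof of the next proposition follows the pull-tight and combinatorial arguments of Almgren and Pitts.

**Proposition 6.3.** *Suppose that $t$ is not the mass of a critical varifold, and let $P\ge1$ and $\eta>0$. For all sufficiently small $\epsilon>0$, every family $F\colon X\to\mathcal X_{t+\epsilon}$ with $\dim X\le P$ is homotopic to a family in $\mathcal X_{t-\epsilon}$, through a homotopy with $\mathbf M(F_s(x))\le\mathbf M(F(x))+\eta$.*

*Proof.* We work in the compact space of varifolds of mass at most $t+1$. Let $\mathcal V$ be the compact set of limits of sequences $|T_i|$ with $T_i\in\mathcal X$ and $\mathbf M(T_i)\to t$. Let $\mathcal S\subset\mathcal V$ be the closed subset of varifolds that are stationary for all vector fields vanishing on $\Gamma$. By compactness and lower semicontinuity, each $W\in\mathcal V$ satisfies $\|W\|\ge\|T\|$ for some $T\in\mathcal X$. So no element of $\mathcal S$ is integral.

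*Step 1: many places of descent.* Let $W\in\mathcal S$, and let $u$ be the distance to $\Gamma$ or to a point outside $\Gamma$. Test stationarity with the field $\chi(u/r)\,u\nabla u$, where $\chi$ is a cutoff function. Its divergence along any $k$-plane is bounded independently of $r$. On $\{u=0\}$ this divergence is at least $1$, because that set has dimension less than $k$. Letting $r\to0$ gives $\|W\|(\{u=0\})=0$.

Thus $\|W\|$ charges neither $\Gamma$ nor any point. Since $W$ is not integral, there are infinitely many points of $M\setminus\Gamma$ in no neighbourhood of which it is integral. Put $N=3^{2P+1}$. Around $N$ of these points, choose closed balls in $M\setminus\Gamma$ of a common radius $r_W\le r_0$, at mutual distances greater than $2r_W$.

Theorem 6.2 and Lemma 3.2 give $g_W>0$ with the following property. If $\mathbf F(|T|,W)<g_W$, then in each of these balls, and for every $\delta>0$, there is a path of cycles $\gamma$ starting at $0$ such that
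$$\mathbf M(T+\gamma(s))\le\mathbf M(T)+\delta\ \text{ for all }s,\qquad \mathbf M(T+\gamma(1))\le\mathbf M(T)-g_W.\tag{6.1}$$
Cover $\mathcal S$ by finitely many of the open $\mathbf F$-balls of radius $g_W$ about points $W\in\mathcal S$. Let $\mathcal N$ be their union and $g$ the least of their radii. If $\mathcal S$ is empty, take $\mathcal N=\emptyset$ and $g=1$.

*Step 2: pulling tight.* Choose an open set $\mathcal N'\supset\mathcal S$ with closure in $\mathcal N$. By compactness of $\mathcal V\setminus\mathcal N'$, there are finitely many smooth vector fields $\xi_j$ vanishing on $\Gamma$, and continuous functions $\psi_j\ge0$, such that:

- the first variation satisfies $\delta W(\xi_j)<-2$ wherever $\psi_j(W)>0$;
- $\psi=\sum_j\psi_j$ is at most $1$, and equals $1$ on an open neighbourhood $\mathcal O$ of $\mathcal V\setminus\mathcal N'$.

Move each $W$ by the flow of $\sum_j\psi_j(W)\xi_j$. The second derivative of mass along this flow is bounded by a constant times $\psi(W)^2$. So there is $h>0$ such that, for $s\le h$, the flow for time $s$ lowers mass by at least $s\psi(W)$ and carries $\overline{\mathcal N'}$ into $\mathcal N$.

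Take $\epsilon<\min\{h/5,g/4,1/4\}$ so small that $|T|\in\mathcal O\cup\mathcal N'$ whenever $T\in\mathcal X$ and $|\mathbf M(T)-t|\le4\epsilon$. Applying the flows to $F$ gives a map $H\colon X\times[0,h]\to\mathcal X$. It is continuous in the flat norm and as a map to varifolds, and it does not increase mass. At time $h$, each chain has mass less than $t-3\epsilon$ or has its varifold in $\mathcal N$.

The map $H$ need not be continuous in mass. Triangulate $X\times[0,h]$ finely, and use Proposition 4.4 to extend the restriction of $H$ to the vertices and to $X\times\{0\}$. As the mesh and the tolerance tend to zero, these extensions converge to $H$ uniformly in the flat norm, with masses at most $\mathbf M\circ H+o(1)$. By lower semicontinuity and compactness, they converge uniformly as varifolds.

Hence $F$ is homotopic, with mass increase at most $\eta/2$, to a family $F'$ in $\mathcal X_{t+2\epsilon}$ such that for every $x$
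$$\mathbf M(F'(x))<t-3\epsilon\quad\text{or}\quad|F'(x)|\in\mathcal N.$$

*Step 3: descending.* Embed $X$ in $\mathbb R^{2P+1}$. Take a cubical grid so fine that $F'$ oscillates by at most $\delta$ in mass on the double of each cube. Consider the closed cubes $c$ that contain a point $x_c$ with $|F'(x_c)|\in\mathcal N$. Step 1 provides $N$ balls of a common radius $r_c$ for each such cube.

Go through these cubes in order of increasing $r_c$. For each, select one of its balls that is disjoint from the balls already selected for the cubes touching it. This is possible because there are at most $N-1$ such cubes, and each ball already selected meets at most one of the $N$ candidates.

Let $\gamma_c$ be a path in the selected ball satisfying (6.1) for $F'(x_c)$. Choose continuous cutoffs $t_c$ with values in $[0,1]$, equal to $1$ on $c$ and supported in the concentric cube of $3/2$ times the size. Define
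$$F'_s(x)=F'(x)+\sum_c\gamma_c(s\,t_c(x)).$$
At each $x$ there are at most $N$ nonzero terms. Their supports are disjoint, so their effects on mass add. Each term raises mass by at most $3\delta$. If $|F'(x)|\in\mathcal N$, then at $s=1$ some term lowers mass by at least $g-2\delta$. For small $\delta$, the homotopy therefore raises mass by at most $\eta/2$ and ends in $\mathcal X_{t-\epsilon}$. ∎

*Proof of Theorem 6.1.* Let $(b,e)$ be a bar of degree $d$, and take $P=d+1$.

Suppose that $b$ is not the mass of a critical varifold. Choose $\eta$ with $b+2\eta<e$, and apply Proposition 6.3 with $\epsilon\le\eta$. The image of $V_{b+\epsilon}$ in $V_{b+2\eta}$ then comes from $V_{b-\epsilon}$. This contradicts (∗).

Suppose that $e$ is finite and is not such a mass. Choose $s\in(b,e)$ and $\eta<e-s$. Apply Proposition 6.3 to a null-homology, as in the proof of Theorem 5.1. It shows that a class in $V_s$ that vanishes in $V_{e+\epsilon}$ already vanishes at the level $\max\{s+\eta,e-\epsilon\}<e$. This again contradicts (∗). ∎

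Theorems 4.1, 5.1 and 6.1 together prove the main theorem.

### 6.2. The mountain pass theorem

We conclude with the counterpart of the theorem of Morse and Tompkins. A strict local minimizer of mass $b$, in the flat topology, is an isolated point of $\mathcal X_b$. The following result therefore contains the statement made in the introduction.

**Corollary 6.4.** *Suppose that $T,T'\in\mathcal X_b$ are homologous and lie in different connected components of $\mathcal X_b$. Then there is a critical varifold whose mass $e$ satisfies*
$$b<e\le b+C(1+b)^{-\frac{k}{n-k}} .$$

*Proof.* Write $T-T'=\partial A$ and slice $A$ into finitely many pieces supported in small balls. By Lemma 3.2, there is a path from $T$ to $T'$. Let $e$ be the infimum of the levels $s$ for which such a path exists in $\mathcal X_s$.

If $e\le b$, then $T$ and $T'$ lie in one component of $\mathcal X_s$ for every $s>b$. The intersection of these nested compact connected sets is a connected subset of $\mathcal X_b$, contrary to the hypothesis. So $e>b$.

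Theorem 5.1 in degree $0$, applied to $[T]-[T']\in V_b$, gives the upper bound. If $e$ were not the mass of a critical varifold, Proposition 6.3 with $\eta<e-b$ would produce a path from $T$ to $T'$ below level $e$. ∎

**Remark 6.5.** The existence statement also holds for Plateau's problem in $\mathbb R^n$, for compactly supported chains with a nonempty boundary $\Gamma$. Place $T$ and $T'$ in a large flat torus. Folding the torus onto a cube is 1-Lipschitz and fixes both chains, so they still lie in different components of the sublevel set. The level $e$ is bounded, independently of the torus, by the height of one fixed Euclidean path. By the monotonicity formula, the critical varifold lies within distance $c_ke^{1/k}$ of $\Gamma$, where $c_k$ depends only on $k$. For a sufficiently large torus it is therefore a varifold in $\mathbb R^n$.
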